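\documentclass[12pt]{article}
\usepackage{amssymb, amsmath, amsthm}
\usepackage[utf8]{inputenc}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\newtheorem{The}{Theorem}[section]
\newtheorem{Lem}[The]{Lemma}
\newtheorem{Prop}[The]{Proposition}
\newtheorem{Cor}[The]{Corollary}
\newtheorem{Def}[The]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Proj}{\mathbb{P}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Per}{\mathcal{P}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\Kur}{\operatorname{Kur}}
\newcommand{\Rel}{\operatorname{Rel}}
\newcommand{\rk}{\operatorname{rk}}

\begin{document}

\begin{center}
{\Large\bf Deformations of Calabi-Yau Threefolds\\[1ex] without the $\partial\bar\partial$-Lemma}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace{1ex}

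\noindent{\small{\bf Abstract.} We prove that every compact complex threefold $X$ with trivial canonical bundle has at least $b_3(X)/2-1$ moduli. This is the number given by the Bogomolov-Tian-Todorov theorem in the K\"ahler case, but we make no metric or cohomological assumption and allow the deformations to be obstructed. The bound follows from a structure theorem: the deformation space of $X$ with a holomorphic volume form is the relative critical locus of a single holomorphic function, which also generates the period map. We then extend the smoothing theorem of Friedman, Kawamata, Ran and Tian for nodal threefolds beyond the $\partial\bar\partial$-setting. An example shows that the analogous bound fails in dimension $5$, even for page-$1$-$\partial\bar\partial$-manifolds.}

\vspace{2ex}

\section{Introduction}\label{section:Introduction}

In this paper, we ask how much of the deformation theory of K\"ahler Calabi-Yau threefolds follows from the triviality of the canonical bundle alone. By a {\bf Calabi-Yau manifold} we mean a connected compact complex manifold $X$ that carries a non-vanishing holomorphic form $u$ of top degree.

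If such an $X$ is K\"ahler, or if its Fr\"olicher spectral sequence degenerates at $E_1$, then its Kuranishi space $\Kur(X)$ is smooth. This is the Bogomolov-Tian-Todorov theorem ([Tia87], [Tod89], [Ran92], [Kaw92]). For a threefold, the dimension of $\Kur(X)$ is then the topological invariant $b_3(X)/2-1$. Smoothness fails for general Calabi-Yau threefolds, as the examples of Nakamura [Nak75] and Ghys [Ghy95] show.

Later work has looked for weaker conditions under which the obstructions vanish (see e.g. [Got04], [WX25]). Popovici, Stelzig and Ugarte [PSU22] proposed to retain only the {\it essential} deformations. On a page-$1$-$\partial\bar\partial$-manifold of dimension $n$, these are parametrised by the space $E_2^{n-1,\,1}(X)=E_\infty^{n-1,\,1}(X)$ of the Fr\"olicher spectral sequence. They showed these deformations to be unobstructed under a further hypothesis on contractions of forms. This raises the question of whether a Calabi-Yau manifold always has at least $\dim E_\infty^{n-1,\,1}(X)$ moduli.

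\vspace{2ex}

(I)\, Our first result answers this question for {\bf all Calabi-Yau threefolds}. Let $\Kur_{CY}(X)\subset\Kur(X)$ be the closed analytic subspace over which the canonical bundle remains trivial (see $\S.$\ref{subsection:Kuranishi}).

\begin{The}\label{The:moduli} Let $X$ be an arbitrary {\bf Calabi-Yau threefold}.

\vspace{1ex}

(i)\, Every irreducible component of $\Kur_{CY}(X)$ has {\bf dimension at least}
$$\frac{b_3(X)}{2}-1=\dim E_\infty^{2,\,1}(X).$$

(ii)\, At every smooth point of the reduced space $\Kur_{CY}(X)_{red}$ near the origin, the Kodaira-Spencer map of the family over this space has {\bf rank at least} $b_3(X)/2-1$.

\vspace{1ex}

In particular, if $X$ is {\bf rigid}, then $b_3(X)=2$.
\end{The}

Thus, a Calabi-Yau page-$1$-$\partial\bar\partial$-threefold always has at least $\dim E_2^{2,\,1}(X)$ moduli. Likewise, every Calabi-Yau structure on a connected sum of $g$ copies of $S^3\times S^3$ has at least $g-1$ moduli, the number expected in Reid's picture [Rei87]. For comparison, Kuranishi's general estimate $h^1(T^{1,\,0}X)-h^2(T^{1,\,0}X)=h^{2,\,1}_{\bar\partial}-h^{1,\,1}_{\bar\partial}$ is often negative. We stress that Theorem \ref{The:moduli} counts moduli. It does not claim that a prescribed infinitesimal deformation is unobstructed.

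\vspace{2ex}

(II)\, We deduce Theorem \ref{The:moduli} in $\S.$\ref{section:generating} from a description of the deformation space $\M(X)\simeq\Kur_{CY}(X)\times(\C,\,0)$ of the pair $(X,\,u)$. This germ carries the {\bf period map}
$$\Per:\M(X)\longrightarrow H^3_{DR}(X,\,\C), \hspace{3ex} (X_s,\,u_s)\mapsto[u_s].$$
Put $m:=b_3(X)/2$. The subspace $F^2H^3$ of classes represented by closed forms of type $(3,\,0)+(2,\,1)$ is Lagrangian for the intersection form (Lemma \ref{Lem:duality}). Choose a symplectic basis $a_1,\dots,a_m,b_1,\dots,b_m$ of $H^3_{DR}(X,\,\C)$ such that the $a_i$'s span $F^2H^3$. Let $(x,\,p)$ be the associated coordinates, so that $[u]=(x^0,\,0)$.

\begin{The}\label{The:generating} Let $X$ be an arbitrary {\bf Calabi-Yau threefold}. There exist an integer $\delta\geq 0$ and a germ of {\bf holomorphic function} $W(x,\,y)$ on $\C^m\times\C^\delta$, vanishing to order at least $3$ at $(x^0,\,0)$, such that
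$$\M(X)\simeq\bigg\{\frac{\partial W}{\partial y_1}=\dots=\frac{\partial W}{\partial y_\delta}=0\bigg\}$$
as possibly non-reduced germs. Under this isomorphism, the period map is
$$\Per(x,\,y)=\bigg(x,\,\frac{\partial W}{\partial x}(x,\,y)\bigg).$$
\end{The}

The integer $\delta$ is defined cohomologically in Definition \ref{Def:defect}. It vanishes when the Fr\"olicher spectral sequence degenerates at $E_1$, and $W$ is then the classical prepotential (cf. [BG83]). In general, we get the following substitute for the local Torelli theorem.

\begin{Cor}\label{Cor:periods} For every Calabi-Yau threefold $X$, exactly one of the following holds.

\vspace{1ex}

(a)\, There is a curve through the origin of $\M(X)$ along which the {\bf periods are constant}.

\vspace{1ex}

(b)\, $\M(X)$ is a {\bf complete intersection} of dimension $m$, and $\Per$ is a {\bf finite} map onto a Lagrangian germ.

\vspace{1ex}

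In case (b), for a suitable choice of the $b_i$'s, the map $x:\M(X)\to(F^2H^3,\,[u])$ is finite and {\bf surjective}.
\end{Cor}

\vspace{1ex}

(III)\, In $\S.$\ref{section:nodal}, we turn to {\bf conifold transitions}. Define the {\bf excess} of a Calabi-Yau threefold by
$$e(X):=\dim\Kur_{CY}(X)-\bigg(\frac{b_3(X)}{2}-1\bigg).$$
By Theorem \ref{The:generating}, $0\leq e(X)\leq\delta$. Let $C_1,\dots,C_k\subset X$ be disjoint smooth rational curves with normal bundle $\Oc(-1)^{\oplus 2}$. Contracting them produces a compact complex space $X_0$ with nodes $q_1,\dots,q_k$. For $S\subset\{1,\dots,k\}$, put
$$\Rel(S):=\bigg\{\lambda\in\C^S\,\bigg|\,\sum_{i\in S}\lambda_i\,[C_i]=0 \mbox{ in } H^4_{DR}(X,\,\C)\bigg\}, \hspace{3ex} \rho(S):=\dim\Rel(S).$$
We write $\Rel$ and $\rho$ when $S=\{1,\dots,k\}$.

\begin{The}\label{The:nodal} Let $X$ be an arbitrary {\bf Calabi-Yau threefold} and let $X_0$ be as above.

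\vspace{1ex}

(i)\, There is a subset $S$ with $\rho(S)\geq\rho-e(X)$ and a deformation of $X_0$ over a disc, with trivial dualising sheaves, that {\bf smooths} exactly the nodes $q_i$ with $i\in S$.

\vspace{1ex}

(ii)\, Suppose that $e(X)=0$. Then $X_0$ can be deformed to a smooth Calabi-Yau threefold {\bf if and only if} there is a relation $\sum\lambda_i\,[C_i]=0$ with all $\lambda_i\neq 0$. Moreover, all sufficiently small Calabi-Yau smoothings of $X_0$ again have excess $0$.
\end{The}

For instance, if the curves are homologous to zero, all but at most $e(X)$ of the nodes can be smoothed. The criterion in (ii) is due to Friedman [Fri86], who obtained smoothings when the curves span $H^{2,\,2}_{\bar\partial}(X)$. Kawamata [Kaw92], Ran [Ran92] and Tian [Tia92] removed the spanning condition when $X_0$ has a resolution that is K\"ahler or a $\partial\bar\partial$-manifold. These results and their extensions (see [FL22]) rest on unobstructedness. Our hypothesis concerns only the {\it dimension} of $\Kur_{CY}(X)$, and it passes to the smoothing, so (ii) can be iterated. We do not know whether the loss of $e(X)$ in (i) actually occurs.

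\vspace{2ex}

(IV)\, Finally, we work out examples in $\S.$\ref{section:examples}. One of them shows that Theorem \ref{The:moduli} does not extend to all dimensions.

\begin{Prop}\label{Prop:dim5} There exists a Calabi-Yau page-$1$-$\partial\bar\partial$-manifold $X$ of dimension $5$ with $\dim\Kur(X)<\dim E_\infty^{4,\,1}(X)$.
\end{Prop}

We leave the case of dimension $4$ open.

\vspace{2ex}

Several ingredients of the proofs come from earlier work. Deforming $u$ as a closed decomposable form is the approach of Hitchin [Hit00] and Goto [Got04], and Hitchin exploited the fact that these forms make up a Lagrangian cone. Goto observed that the obstructions are $d$-exact, a form of Kodaira's principle (cf. [Man04]), and his criterion gives unobstructedness when $\delta=0$. Clemens [Cle02] described deformation spaces of curves and bundles on Calabi-Yau threefolds as gradient loci, and relative critical loci are the local models for Lagrangians in derived algebraic geometry [JS19]. Our proofs use no derived geometry. Their key point is that, in dimension $3$, the $d$-exact obstructions are {\it dual} to the infinitesimal deformations that leave the periods fixed. So every potential equation comes with an extra variable.

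\section{Background and preliminaries}\label{section:background}

\subsection{The truncated De Rham complex}\label{subsection:truncated}

For a complex threefold $Y$, not necessarily compact, put
$$\F^k(Y):=C^\infty_{3,\,k-3}(Y)\oplus C^\infty_{2,\,k-2}(Y).$$
These spaces form a subcomplex of the De Rham complex. We denote its cohomology by $H^k_\F(Y)$ and the natural maps by $j_k:H^k_\F(Y)\to H^k_{DR}(Y,\,\C)$. The space $H^2_\F(Y)$ consists of the closed holomorphic $2$-forms. Separating the two columns of $\F^\bullet$ gives the exact sequence
\begin{equation}\label{eqn:columns}H^{2,\,0}_{\bar\partial}(Y)\stackrel{d}{\longrightarrow}H^{3,\,0}_{\bar\partial}(Y)\longrightarrow H^3_\F(Y)\longrightarrow H^{2,\,1}_{\bar\partial}(Y)\longrightarrow H^{3,\,1}_{\bar\partial}(Y).\end{equation}
For bidegree reasons, the product of any two forms in $\F^\bullet$ is zero.

\begin{Lem}\label{Lem:duality} Let $X$ be a compact complex threefold.

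\vspace{1ex}

(i)\, The space $F^2H^3=\mbox{\rm Im}\,j_3$ is {\bf Lagrangian} in $H^3_{DR}(X,\,\C)$.

\vspace{1ex}

(ii)\, The following pairing is well defined and {\bf non-degenerate}:
$$\ker j_3\times\ker j_4\longrightarrow\C, \hspace{3ex} ([d\beta],\,[R])\mapsto\int_X\beta\wedge R.$$
Here $\beta$ is any smooth $2$-form such that $d\beta\in\F^3(X)$.
\end{Lem}

\noindent {\it Proof.} Let $Q^\bullet$ be the quotient of the De Rham complex by $\F^\bullet$. Integration pairs $\F^k$ with $Q^{6-k}$, and it pairs the columns $(3,\,\bullet)$, $(2,\,\bullet)$ of $\F^\bullet$ with the columns $(0,\,\bullet)$, $(1,\,\bullet)$ of $Q^\bullet$. By Serre duality and the five lemma, the induced pairing
\begin{equation}\label{eqn:Serre}H^k_\F(X)\times H^{6-k}(Q^\bullet)\longrightarrow\C\end{equation}
is non-degenerate. Classes in $H^l(Q^\bullet)$ are represented by the $l$-forms whose differential lies in $\F^{l+1}$.

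(i)\, By (\ref{eqn:Serre}), a De Rham class is orthogonal to $\mbox{Im}\,j_3$ if and only if it maps to zero in $H^3(Q^\bullet)$. This means that it lies in $\mbox{Im}\,j_3$.

(ii)\, Write $R=d\gamma$. By Stokes,
$$\int_X\beta\wedge R=-\int_Xd\beta\wedge\gamma,$$
so the integral depends only on the forms $d\beta$ and $R$. It vanishes if $\beta\in\F^2$ or $\gamma\in\F^3$. Hence the pairing is well defined.

If $[d\beta]$ is orthogonal to $\ker j_4$, then $\int_Xd\beta\wedge\gamma=0$ for every $3$-form $\gamma$ with $d\gamma\in\F^4$. So $[d\beta]=0$ in $H^3_\F(X)$, by (\ref{eqn:Serre}) with $k=3$. If $[R]$ is orthogonal to $\ker j_3$, then $\int_X\beta\wedge R=0$ for every $2$-form $\beta$ with $d\beta\in\F^3$. So $[R]=0$ in $H^4_\F(X)$, by (\ref{eqn:Serre}) with $k=4$. \hfill $\Box$

\begin{Def}\label{Def:defect} We put $\delta:=\dim\ker j_3=\dim\ker j_4$.\end{Def}

Thus, $\dim H^3_\F(X)=m+\delta$. If $X$ is Calabi-Yau, then $[u]\neq 0$ because $\int_Xu\wedge\bar u\neq 0$. So $F^3H^3=\C\,[u]$ is a line, and $E_\infty^{2,\,1}(X)=F^2H^3/F^3H^3$ has dimension $m-1$.

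\subsection{Deformations of volume forms}\label{subsection:volume}

Let $Y$ be a complex threefold, possibly non-compact, with a non-vanishing holomorphic $3$-form $u$. Let $A$ be a local Artin $\C$-algebra with maximal ideal $\m_A$. A {\it deformation of $(Y,\,u)$} over $A$ is a deformation of $Y$ together with a relative holomorphic $3$-form extending $u$.

We call a $3$-form with coefficients in $A$ {\bf decomposable} if it has the shape
$$\Omega=f\,e^\psi\lrcorner u:=f\,\bigg(u+\psi\lrcorner u+\frac{1}{2}\,\psi\lrcorner\psi\lrcorner u+\frac{1}{6}\,\psi\lrcorner\psi\lrcorner\psi\lrcorner u\bigg),$$
where $f\in 1+C^\infty(Y)\otimes\m_A$ and $\psi\in C^\infty_{0,\,1}(Y,\,T^{1,\,0}Y)\otimes\m_A$. In local coordinates,
\begin{equation}\label{eqn:product}\Omega=e_1\wedge e_2\wedge e_3,\end{equation}
where $e_i$ equals $dz_i+\psi\lrcorner dz_i$ up to an invertible factor.

We use the standard description of deformations by the forms $\psi$ (see [GM90], [Man22], and [Got04] for volume forms). A decomposable form $\Omega$ is closed if and only if $\bar\partial\psi=\frac{1}{2}\,[\psi,\,\psi]$ and $\Omega$ is holomorphic for the structure defined by $\psi$. Every deformation of $(Y,\,u)$ is represented by a closed decomposable form $\Omega$. If the deformation extends along a surjection $A'\to A$, then $\Omega$ lifts to a closed decomposable form over $A'$.

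Over $\C[\varepsilon]/(\varepsilon^2)$, the closed decomposable forms are the forms $u+\varepsilon a$ with $a\in\F^3(Y)$ and $da=0$. Such a deformation is trivial exactly when $a=d(v\lrcorner u)$ for a smooth $(1,\,0)$-vector field $v$. So the {\it first-order deformations} of $(Y,\,u)$ are classified by $H^3_\F(Y)$.

\vspace{2ex}

Let $P$ be the local ring of a smooth germ, with maximal ideal $\m$, and let $I\subset\m^2$ be an ideal. Suppose that $P/I$ carries a {\it versal} deformation of $(Y,\,u)$. In particular, a morphism $P/I\to A$ lifts along a surjection $A'\to A$ of Artin algebras whenever the induced deformation does. By the Artin-Rees lemma, we can fix $\nu\geq 2$ with $I\cap\m^\nu\subset\m I$. Then
$$\widetilde A:=P/(\m I+\m^\nu)\longrightarrow A:=P/(I+\m^\nu)$$
has kernel $I/\m I$. Let $\widetilde\Omega$ be any decomposable form over $\widetilde A$ whose reduction to $A$ is closed and represents the given deformation. The form $d\widetilde\Omega$ has coefficients in $I/\m I$. For $\ell\in(I/\m I)^\star$, put
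$$R_\ell:=\ell(d\widetilde\Omega).$$
The next statement is the form of Kodaira's principle that we need.

\begin{Lem}\label{Lem:obstructions} (i)\, The form $R_\ell$ lies in $\F^4(Y)$ and is {\bf $d$-exact}.

\vspace{1ex}

(ii)\, The linear map $(I/\m I)^\star\ni\ell\mapsto[R_\ell]\in H^4_\F(Y)$ is {\bf injective}.

\vspace{1ex}

(iii)\, If the deformation over $A$ extends to $\widetilde A$ on an open subset $Y'\subset Y$, then $[R_\ell]$ restricts to zero in $H^4_\F(Y')$.
\end{Lem}

\noindent {\it Proof.} (i)\, Extend $\ell$ to a linear form on $\widetilde A$. Then $R_\ell=d(\ell(\widetilde\Omega))$. By (\ref{eqn:product}), each term of $d\widetilde\Omega$ contains two of the three factors $e_i$, so $e_i\wedge e_j\wedge d\widetilde\Omega=0$ for all $i,j$. Since $\m$ annihilates $I/\m I$, this gives $dz_i\wedge dz_j\wedge R_\ell=0$ for all $i,j$. So $R_\ell$ has no component of type $(1,\,3)$.

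(ii)\, Suppose that $\ell\neq 0$ and $R_\ell=da$ with $a\in\F^3(Y)$. Put $A':=\widetilde A/\ker\ell$. The kernel of $A'\to A$ is spanned by an element $\varepsilon$ with $\ell(\varepsilon)=1$. Let $\Omega'$ be the reduction of $\widetilde\Omega$ to $A'$. Replacing $(f,\,\psi)$ by $(f+\varepsilon g,\,\psi+\varepsilon\chi)$ adds $\varepsilon\,(gu+\chi\lrcorner u)$ to $\Omega'$, and $gu+\chi\lrcorner u$ can be any element of $\F^3(Y)$. So $\Omega'-\varepsilon a$ is decomposable and closed.

By versality, $P/I\to A$ lifts to $A'$. The resulting morphism $P\to A'$ and the canonical projection $P\to A'$ agree modulo $\varepsilon$. Since $\m\,\varepsilon=0$, they agree on $\m^2$, hence on $I$. But the former vanishes on $I$, while the latter maps $I$ onto $\C\,\varepsilon$. This is a contradiction.

(iii)\, On $Y'$, there is a closed decomposable form over $\widetilde A$ with the same reduction as $\widetilde\Omega$. By the computation in (ii), it differs from $\widetilde\Omega$ by an element of $\F^3(Y')\otimes I/\m I$. Hence $R_\ell\in d\F^3(Y')$. \hfill $\Box$

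\subsection{The Kuranishi family of a pair $(X,\,u)$}\label{subsection:Kuranishi}

Let $X$ be a Calabi-Yau threefold with a fixed Hermitian metric. We use Kuranishi's theorem in the following form ([Kur65], [GM90]). There is a holomorphic map $t\mapsto\psi(t)$ from a neighbourhood of $0$ in $H^{0,\,1}(X,\,T^{1,\,0}X)$ to the H\"older space $C^{2,\,\alpha}_{0,\,1}(X,\,T^{1,\,0}X)$. Its Taylor coefficients are smooth, $\psi(0)=0$, and the harmonic part of $\psi(t)$ is $t$. The points of the germ $\Kur(X)$, ordinary or with values in Artin algebras, are those $t$ for which $\psi(t)$ is integrable. The resulting family $(X_t)$ is versal at $0$, its Kodaira-Spencer map at $0$ is bijective, and it is complete at all nearby points.

Define a first-order operator $D_\psi$ from functions to $(0,\,1)$-forms by
$$D_\psi f\wedge u=-\partial(f\,\psi\lrcorner u).$$
The $(3,\,1)$-component of $d(f\,e^\psi\lrcorner u)$ is $(\bar\partial f-D_\psi f)\wedge u$. Let $G''$ be the Green operator of the $\bar\partial$-Laplacian. For small $t$ and $c\in\C$, put
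\begin{equation}\label{eqn:Omega}f(t):=(\mbox{Id}-\bar\partial^\star G''D_{\psi(t)})^{-1}(1), \hspace{3ex} \Omega(t,\,c):=(1+c)\,f(t)\,e^{\psi(t)}\lrcorner u.\end{equation}
The Neumann series shows that $\Omega$ is a holomorphic family of $C^{2,\,\alpha}$-forms with smooth Taylor coefficients.

\begin{Def}\label{Def:M} The germ $\M(X)\subset H^{0,\,1}(X,\,T^{1,\,0}X)\times\C$ is defined by the ideal generated by the functions $\int_X\beta\wedge d\Omega(t,\,c)$, where $\beta$ ranges over the smooth $2$-forms.
\end{Def}

Its points, ordinary or with values in Artin algebras, are the solutions of $d\Omega(t,\,c)=0$. This equation does not involve $c$ and forces $\psi(t)$ to be integrable. So
$$\M(X)=\Kur_{CY}(X)\times(\C,\,0)$$
for a closed subspace $\Kur_{CY}(X)$ of $\Kur(X)$.

Conversely, suppose that $f\,e^{\psi(t)}\lrcorner u$ is closed. Then $\bar\partial f=D_{\psi(t)}f$, so the Hodge decomposition of $f$ reads $f=f_0+\bar\partial^\star G''D_{\psi(t)}f$ with $f_0$ constant. Hence $f=f_0\,f(t)$. Two consequences follow. First, the points of $\Kur_{CY}(X)$ are exactly the $t\in\Kur(X)$ for which $K_{X_t}$ is trivial. Second, by the same argument over Artin algebras, $\Omega$ is a {\it versal} deformation of $(X,\,u)$ over $\M(X)$.

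In particular, the map
\begin{equation}\label{eqn:tangent}T_0\M(X)\longrightarrow H^3_\F(X), \hspace{3ex} \xi\mapsto[(\xi\Omega)(0)],\end{equation}
is surjective. It is also injective. Indeed, a vector in its kernel induces the trivial deformation of $X$, so it is a multiple of $\partial/\partial c$, and $\partial/\partial c$ maps to $[u]\neq 0$.

\section{The generating function and the number of moduli}\label{section:generating}

In this section, we prove Theorems \ref{The:generating} and \ref{The:moduli} and Corollary \ref{Cor:periods}.

Choose a smooth germ $V$ with $\M(X)\subset V\subset H^{0,\,1}(X,\,T^{1,\,0}X)\times\C$ and $T_0V=T_0\M(X)$. Let $P$ be its local ring and let $I\subset\m^2$ be the ideal of $\M(X)$. We restrict the family (\ref{eqn:Omega}) to $V$ and use its Taylor expansion as the form $\widetilde\Omega$ of Lemma \ref{Lem:obstructions}. Note that $\Omega$ has the shape (\ref{eqn:product}) on all of $V$, although it is closed only on $\M(X)$.

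\begin{Lem}\label{Lem:test} Let $\eta$ be a holomorphic family of continuous $2$-forms on $X$ parametrised by $V$. Then the function $g:=\int_X\eta\wedge d\Omega$ lies in $I$, and
$$\ell(g)=\int_X\eta(0)\wedge R_\ell \hspace{3ex} \mbox{for all } \ell\in(I/\m I)^\star.$$
\end{Lem}

\noindent {\it Proof.} For every $r$, the expansion of $d\Omega$ vanishes over $P/(I+\m^r)$. So $g$ lies in $\bigcap_r(I+\m^r)=I$. Over $\widetilde A$, the form $d\Omega$ has coefficients in $I/\m I$, which $\m$ annihilates. So only $\eta(0)$ contributes to the image of $g$ in $I/\m I$. \hfill $\Box$

\vspace{2ex}

Let $G$ be the Green operator of the $d$-Laplacian. We write the Hodge decomposition of $\Omega$ as
$$\Omega=\pi+d\beta+\gamma, \hspace{3ex} \mbox{with } \pi \mbox{ harmonic}, \hspace{2ex} \beta:=d^\star G\,\Omega, \hspace{2ex} \gamma:=d^\star G\,d\Omega.$$
All the terms depend holomorphically on the point of $V$, and $d\gamma=d\Omega$. Define holomorphic functions $x_i$, $p_i$ and $W$ on $V$ by
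\begin{equation}\label{eqn:W}[\pi]=\sum\limits_{i=1}^m(x_i\,a_i+p_i\,b_i), \hspace{5ex} W:=\frac{1}{2}\,\bigg(\sum\limits_{i=1}^mx_i\,p_i-\int_X\beta\wedge d\Omega\bigg).\end{equation}
Our convention is that $\int_Xa_i\wedge b_i=1$. On $\M(X)$, the map $(x,\,p)$ is the period map.

\begin{Lem}\label{Lem:dW} Let a dot denote the derivative along any holomorphic vector field on $V$. Then
\begin{equation}\label{eqn:dW}\dot W=\sum\limits_{i=1}^mp_i\,\dot x_i-\int_X\dot\beta\wedge d\Omega.\end{equation}
\end{Lem}

\noindent {\it Proof.} By (\ref{eqn:product}), each term of $\dot\Omega$ has a factor in common with $\Omega$. So $\Omega\wedge\dot\Omega=0$. We integrate this identity over $X$ and expand it.

By Stokes, an exact $3$-form pairs to zero with every closed one. A co-exact $3$-form pairs to zero with every harmonic or co-exact one, because the Hodge star maps these to harmonic or exact forms, which are $L^2$-orthogonal to the co-exact forms. What remains is
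$$0=\int_X\pi\wedge\dot\pi+\int_Xd\beta\wedge\dot\gamma+\int_X\gamma\wedge d\dot\beta.$$
Using Stokes and $d\gamma=d\Omega$, we rewrite this as
$$0=\sum\limits_{i=1}^m(x_i\,\dot p_i-p_i\,\dot x_i)-\int_X\beta\wedge d\dot\Omega+\int_X\dot\beta\wedge d\Omega.$$
On the other hand, (\ref{eqn:W}) gives
$$2\,\dot W=\sum\limits_{i=1}^m(x_i\,\dot p_i+p_i\,\dot x_i)-\int_X\beta\wedge d\dot\Omega-\int_X\dot\beta\wedge d\Omega.$$
Subtracting yields (\ref{eqn:dW}). \hfill $\Box$

\vspace{2ex}

\noindent {\it Proof of Theorem \ref{The:generating}.} Identify $T_0V$ with $H^3_\F(X)$ by (\ref{eqn:tangent}). The differential of $[\pi]$ at $0$ is then $j_3$, whose image is spanned by the $a_i$'s. So $dx_1,\dots,dx_m$ are independent at $0$, their common kernel is $\ker j_3$, and $p_i\in\m^2$ for all $i$. Complete the $x_i$'s to a coordinate system $(x,\,y)$ on $V$ by functions $y_1,\dots,y_\delta$ vanishing at $0$. The vectors $\partial/\partial y_j$ at $0$ form a basis of $\ker j_3$.

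By Lemmas \ref{Lem:dW} and \ref{Lem:test},
\begin{equation}\label{eqn:partials}\frac{\partial W}{\partial y_j}=-\int_X\frac{\partial\beta}{\partial y_j}\wedge d\Omega\in I \hspace{3ex} \mbox{and} \hspace{3ex} \frac{\partial W}{\partial x_i}-p_i=-\int_X\frac{\partial\beta}{\partial x_i}\wedge d\Omega\in I.\end{equation}
The second relation is the formula for the period map. Moreover, $W(0)=0$ and all the first derivatives of $W$ lie in $\m^2$, so $W\in\m^3$.

It remains to show that the functions $\partial W/\partial y_j$ generate $I$. Put $\beta_j:=(\partial\beta/\partial y_j)(0)$. The smooth form $(\partial\Omega/\partial y_j)(0)$ is $d$-exact, so its harmonic and co-exact parts vanish and it equals $d\beta_j$. Thus, the classes $[d\beta_j]$ form a basis of $\ker j_3$.

Let $\ell\in(I/\m I)^\star$ vanish on all the $\partial W/\partial y_j$. By (\ref{eqn:partials}) and Lemma \ref{Lem:test},
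$$\int_X\beta_j\wedge R_\ell=0, \hspace{3ex} j=1,\dots,\delta.$$
Now, $[R_\ell]\in\ker j_4$ by (i) of Lemma \ref{Lem:obstructions}. So $[R_\ell]=0$ by (ii) of Lemma \ref{Lem:duality}, and then $\ell=0$ by (ii) of Lemma \ref{Lem:obstructions}. Therefore, the functions $\partial W/\partial y_j$ span $I/\m I$. By Nakayama's lemma, they generate $I$. \hfill $\Box$

\vspace{2ex}

\noindent {\it Proof of Theorem \ref{The:moduli}.} (i)\, The germ $\M(X)$ is cut out by $\delta$ equations in a smooth germ of dimension $m+\delta$. So each of its components has dimension at least $m$. Since $\M(X)=\Kur_{CY}(X)\times(\C,\,0)$, the claim follows.

(ii)\, Put $B:=\Kur_{CY}(X)_{red}$, let $s\in B$ be near $0$, and put $B':=\Kur_{CY}(X_s)_{red}$. The Kuranishi family of $X$ is complete at $s$, so the family over $B'$ is induced by a map $h:(B',\,0)\to(\Kur(X),\,s)$. Its fibres are Calabi-Yau, so $h$ takes values in $B$. The Kodaira-Spencer map of the family over $B'$ is injective, and it factors as
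$$T_0B'\stackrel{dh}{\longrightarrow}T_sB\longrightarrow H^{0,\,1}(X_s,\,T^{1,\,0}X_s).$$
So the second arrow has rank at least $\dim B'$. By (i) applied to $X_s$, this is at least $m-1$.

Finally, suppose that $X$ is rigid, i.e. that all its small deformations are biholomorphic to $X$. By the Fischer-Grauert theorem [FG65], the family is locally trivial over the smooth part of $B$. Its Kodaira-Spencer map vanishes there, so $m=1$. \hfill $\Box$

\vspace{2ex}

\noindent {\it Proof of Corollary \ref{Cor:periods}.} On the smooth part of $\M(X)_{red}$, we have $dW=\sum p_i\,dx_i$, hence $\sum dp_i\wedge dx_i=0$. So the differential of $\Per$ has isotropic image there, and its rank is at most $m$.

Statement (a) fails if and only if the origin is isolated in its fibre, i.e. if and only if $\Per$ is finite. In that case, the dimension of each component equals the generic rank of $\Per$ on it. By Theorem \ref{The:moduli}, this dimension is exactly $m$. So $\M(X)$ is a complete intersection and its image $L$ is Lagrangian.

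The projectivised tangent cone of $L$ at $[u]$ has dimension $m-1$ in $\Proj^{2m-1}$, on which the symplectic group acts transitively. By Kleiman's transversality theorem, a general Lagrangian subspace $\Lambda$ meets this cone, and also $F^2H^3$, only at $0$. Take the $b_i$'s in $\Lambda$. Then the origin is isolated in the fibre $\{x=x^0\}$. So $x$ is finite, and it is surjective because $\dim\M(X)=m$. \hfill $\Box$

\section{Smoothing of nodal Calabi-Yau threefolds}\label{section:nodal}

In this section, we prove Theorem \ref{The:nodal}. We bound the dimension of the deformation space of $X_0$ from below, and then show that the deformations preserving too many nodes cannot fill a component. Put
$$U:=X\setminus\bigcup_iC_i=X_0\setminus\{q_1,\dots,q_k\}.$$

\subsection{The deformation space of $X_0$}\label{subsection:nodal-setup}

We use the following standard facts.

\vspace{1ex}

$(1)$\, The space $X_0$ has a semi-universal deformation $(X_s)$ over a germ $(D,\,0)$, which is complete at all nearby points ([Gra74], [Bin80]). In a small ball about $q_i$, the family is given by
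$$Q(z):=z_1^2+z_2^2+z_3^2+z_4^2=t_i(s)$$
for a holomorphic function $t_i$ on $D$.

\vspace{1ex}

$(2)$\, A threefold node has depth $3$. So restriction to $U$ is an equivalence between deformations of $X_0$ and deformations of $U$ over Artin algebras, and sections of line bundles extend across the nodes. On a punctured Stein neighbourhood of a node, $H^1(\Oc)=0$, while $H^1(T^{1,\,0})\simeq\C$ is the space of first-order deformations of the node. (See [Sch71], [Fri86].)

\vspace{1ex}

$(3)$\, The relative dualising sheaf of the family is invertible, and $u$ generates it on $X_0$. Its cohomology is computed, compatibly with base change, by a complex $L^0\to L^1\to\cdots$ of finite free $\Oc_{D,\,0}$-modules ([BS76, Chapter III]).

\vspace{1ex}

Choose the complex in $(3)$ to be minimal, so that $L^0$ has rank $1$. Let $D_{CY}\subset D$ be defined by the vanishing of $L^0\to L^1$. Over $D_{CY}$, the form $u$ extends to a generator $(u_s)$ of the relative dualising sheaf. A point of $D$, ordinary or with values in an Artin algebra, lies in $D_{CY}$ exactly when the corresponding dualising sheaf is trivial, and a generator is then a constant multiple of $u_s$. Together with $(2)$, this shows that the forms $(1+c)\,u_s$ define a versal deformation of $(U,\,u)$ over
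$$\M_0:=D_{CY}\times(\C,\,0).$$
After shrinking the balls in $(1)$, we have $u_s=g_i(z,\,s)\,dz/dQ$ near $q_i$. Here $dz/dQ$ is the residue form and $g_i$ is holomorphic and non-vanishing.

Let $N\subset X$ be the preimage of these balls and put $N^\circ:=N\cap U$. Each component of $N$ is a ball bundle about the zero section of $\Oc(-1)^{\oplus 2}\to\Proj^1$.

\begin{Lem}\label{Lem:local} We have $H^2_\F(N)=H^2_\F(N^\circ)$, $H^3_\F(N)=0$ and $H^3_\F(N^\circ)\simeq\C^k$.
\end{Lem}

\noindent {\it Proof.} By Hartogs, $N$ and $N^\circ$ have the same holomorphic forms. This gives the first claim. Let $\mu_r$ be the fibrewise scaling of $N$ and let $E$ be the Euler vector field. Every holomorphic $3$-form $\eta$ on $N$ satisfies $\mu_0^\star\eta=0$, so it is the differential of the holomorphic $2$-form $\int_0^1\mu_r^\star(E\lrcorner\eta)\,dr/r$. Hence the first map in (\ref{eqn:columns}) is surjective, for both $N$ and $N^\circ$.

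The form $u$ identifies $H^{2,\,1}_{\bar\partial}$ with $H^1(T^{1,\,0})$ and $H^{3,\,1}_{\bar\partial}$ with $H^1(\Oc)$. So $H^3_\F(N^\circ)\simeq\C^k$ by (\ref{eqn:columns}) and fact $(2)$.

Along $C_i$, the graded pieces of $T^{1,\,0}X$ for the powers of the ideal of $C_i$ are sums of copies of $\Oc(j+2)$ and $\Oc(j-1)$ with $j\geq 0$. They have no $H^1$. Since $N$ is proper over a Stein space, the theorem on formal functions gives $H^1(N,\,T^{1,\,0}X)=0$. So $H^3_\F(N)=0$. \hfill $\Box$

\begin{Prop}\label{Prop:nodal-bound} Every irreducible component of $\M_0$ has {\bf dimension at least} $m+\rho$.
\end{Prop}

\noindent {\it Proof.} By Lemma \ref{Lem:local}, the Mayer-Vietoris sequence of $\F^\bullet$ for $X=U\cup N$ reads
$$0\to H^3_\F(X)\to H^3_\F(U)\to\C^k\stackrel{\kappa}{\longrightarrow}H^4_\F(X)\to H^4_\F(U)\oplus H^4_\F(N)\to H^4_\F(N^\circ).$$
Write the local ring of $\M_0$ as $P/I$, with $P$ regular and $I\subset\m^2$. By versality,
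\begin{equation}\label{eqn:variables}\dim P\geq\dim H^3_\F(U)=m+\delta+k-\rk\kappa.\end{equation}

We apply Lemma \ref{Lem:obstructions} with $Y=U$ and $Y'=N^\circ$. On $N^\circ$, the deformation extends from $A$ to $\widetilde A$, since it suffices to lift the $t_i$'s and the $g_i$'s. So $(I/\m I)^\star$ injects into the space $O\subset H^4_\F(U)$ of classes that vanish both in $H^4_{DR}(U,\,\C)$ and in $H^4_\F(N^\circ)$.

To bound $\dim O$, we use the Gysin sequence
\begin{equation}\label{eqn:Gysin}H^3_{DR}(U,\,\C)\longrightarrow\C^k\longrightarrow H^4_{DR}(X,\,\C)\longrightarrow H^4_{DR}(U,\,\C).\end{equation}
Its first map is integration over $3$-spheres $\sigma_i$ linking the curves $C_i$. Its second map sends $\lambda$ to $\sum\lambda_i\,[C_i]$. So the kernel $\Gamma$ of its third map has dimension $k-\rho$, and
$$\dim j_4^{-1}(\Gamma)\leq\delta+k-\rho.$$
By the Mayer-Vietoris sequence, every class in $O$ is the restriction of a class in $H^4_\F(X)$, and that class must lie in $j_4^{-1}(\Gamma)$. Moreover, $\mbox{Im}\,\kappa$ restricts to zero on $U$, so it is contained in $j_4^{-1}(\Gamma)$. Therefore,
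\begin{equation}\label{eqn:equations}\dim I/\m I\leq\dim O\leq\delta+k-\rho-\rk\kappa.\end{equation}
The ideal $I$ is generated by $\dim I/\m I$ elements. The claim follows by subtracting (\ref{eqn:equations}) from (\ref{eqn:variables}). \hfill $\Box$

\subsection{Periods of the vanishing cycles}\label{subsection:vanishing}

The next lemma is the usual argument for the necessity of Friedman's condition (cf. [Tia92], [RT09]).

\begin{Lem}\label{Lem:tau} There is a holomorphic map $\tau:(\M_0)_{red}\to\Rel\subset\C^k$ whose $i$-th component is the product of $t_i$ with a non-vanishing function.
\end{Lem}

\noindent {\it Proof.} Outside small balls about the nodes, the nearby fibres $X_s$ are diffeomorphic to $X_0$. So $u_s$ defines a class in $H^3_{DR}(U,\,\C)$. Put $\tau_i(s):=\int_{\sigma_i}u_s$. By (\ref{eqn:Gysin}), $\tau(s)\in\Rel$.

If $t_i(s)=0$, then $\sigma_i$ bounds in the small resolution of the node, to which $u_s$ extends. So $\tau_i(s)=0$. If $t_i(s)\neq 0$, the inclusion of the link $S^2\times S^3$ into the Milnor fibre is an isomorphism on $H_3$. So $\sigma_i$ is homologous to the suitably oriented vanishing sphere $\sqrt{t_i(s)}\,S^3$, where $S^3\subset\mathbb{R}^4$ is the unit sphere. The form $dz/dQ$ is homogeneous of degree $2$ in $z$. Hence, in both cases,
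$$\tau_i(s)=c_i\,t_i(s)\int_{S^3}g_i\Big(\sqrt{t_i(s)}\,w,\,s\Big)\,d\mbox{vol}(w)$$
for a constant $c_i\neq 0$. The integral is an even function of $\sqrt{t_i}$, so it is holomorphic in $s$. It does not vanish at $s=0$. \hfill $\Box$

\begin{Lem}\label{Lem:equisingular} The fibre $\tau^{-1}(0)$ has dimension at most $m+e(X)$.
\end{Lem}

\noindent {\it Proof.} By Lemma \ref{Lem:tau}, this fibre is $Z\times(\C,\,0)$, where $Z\subset D_{CY}$ is the reduced germ $\{t_1=\dots=t_k=0\}$. Over $Z$, the family is a product near each node. So it has a simultaneous small resolution, which is a deformation of $X$ with Calabi-Yau fibres. This deformation is induced by a map $Z\to\Kur_{CY}(X)$.

A tangent vector annihilated by this map induces the trivial first-order deformation of $X$, hence of $U$, hence of $X_0$ by fact $(2)$. It is zero by semi-universality. So the map is an embedding, and $\dim Z\leq\dim\Kur_{CY}(X)=m-1+e(X)$. \hfill $\Box$

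\vspace{2ex}

\noindent {\it Proof of Theorem \ref{The:nodal}.} (i)\, Let $\Sigma$ be any irreducible component of $\M_0$, and let $S$ be the set of indices $i$ such that $t_i$ does not vanish identically on $\Sigma$. By Lemma \ref{Lem:tau}, $\tau$ maps $\Sigma$ into $\Rel(S)$. Proposition \ref{Prop:nodal-bound} and Lemma \ref{Lem:equisingular} give
\begin{equation}\label{eqn:sandwich}m+\rho\leq\dim\Sigma\leq m+e(X)+\rho(S).\end{equation}
So $\rho(S)\geq\rho-e(X)$. Any holomorphic disc in $\Sigma$ through the origin that is not contained in $\bigcup_{i\in S}\{t_i=0\}$ gives, after shrinking, the required deformation.

(ii)\, A Calabi-Yau smoothing gives points $s\in D_{CY}$ at which all the $t_i$'s are non-zero. Then $\tau(s)$ is a relation with no zero coefficient. Conversely, suppose that such a relation exists. Since $e(X)=0$, (\ref{eqn:sandwich}) gives $\Rel(S)=\Rel$. This forces $S=\{1,\dots,k\}$, so the deformation in (i) is a smoothing.

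Finally, (\ref{eqn:sandwich}) gives $\dim D_{CY}=m+\rho-1$. Let $X_s$ be a smooth fibre with $s\in D_{CY}$ near $0$. The family is complete at $s$. As in the proof of (ii) of Theorem \ref{The:moduli}, we get a map $\Kur_{CY}(X_s)_{red}\to(D_{CY},\,s)$ with injective differential. So $\dim\Kur_{CY}(X_s)\leq m+\rho-1$. On the other hand, $b_3(X_s)=b_3(X)+2\rho$ by the topological description of conifold transitions [Cle83]. Hence $e(X_s)\leq 0$, and $e(X_s)=0$ by Theorem \ref{The:moduli}. \hfill $\Box$

\section{Examples and explicit computations}\label{section:examples}

\subsection{Case of the Iwasawa and Nakamura threefolds}\label{subsection:Nakamura}

The Iwasawa manifold has $b_3=10$. Its Kuranishi space is smooth of dimension $6$ and all its small deformations are Calabi-Yau ([Nak75], [Rol11]). So $m=5$, $\delta=e(X)=2$, and $W$ does not depend on $y$. The two variables $y_j$ account for the two non-essential deformations.

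\vspace{1ex}

Now, let $X$ be a Nakamura manifold of class $(3b)$. It has obstructed deformations, it violates the hypothesis of the main theorem of [PSU22], and $\dim E_\infty^{2,\,1}(X)=3$. (See [PSU22, $\S.5.1$], whose coordinates we use.) Put $u=dz_1\wedge dz_2\wedge dz_3$ and
$$\theta_1=\frac{\partial}{\partial z_1}, \hspace{2ex} \theta_2=e^{z_1}\frac{\partial}{\partial z_2}, \hspace{2ex} \theta_3=e^{-z_1}\frac{\partial}{\partial z_3}, \hspace{4ex} \varphi_1=d\bar z_1, \hspace{2ex} \varphi_2=e^{-z_1}d\bar z_2, \hspace{2ex} \varphi_3=e^{z_1}d\bar z_3.$$
The forms $\varphi_j\otimes\theta_i$ give a basis of $H^{0,\,1}(X,\,T^{1,\,0}X)$. They and their brackets are harmonic for the metric that makes the $\theta_i$'s orthonormal. So $\psi(t)=\sum t_{ij}\,\varphi_j\otimes\theta_i$.

When $t_{12}=t_{13}=0$, we have $f(t)=1$ and the $(3,\,1)$-component of $d\Omega$ vanishes. In general, the linear part of this component is $\pm(t_{12}\,\varphi_2-t_{13}\,\varphi_3)\wedge u$. By Nakayama's lemma, it contributes exactly the equations $t_{12}=t_{13}=0$. On this subspace, put $e_i=dz_i+\psi(t)\lrcorner dz_i$. A direct computation gives
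$$d(e_1\wedge e_2\wedge e_3)=2\,t_{11}\,dz_1\wedge d\bar z_1\wedge\Big(t_{23}\,e^{2z_1}\,d\bar z_3\wedge e_3+t_{32}\,e^{-2z_1}\,d\bar z_2\wedge e_2\Big).$$
Therefore,
$$\Kur_{CY}(X)=\{t_{11}\,t_{23}=t_{11}\,t_{32}=0\}\subset\C^7.$$
Here $m=\delta=4$. In accordance with Theorem \ref{The:generating}, these equations are the derivatives of the cubic $t_{11}\,t_{23}\,t_{32}$ with respect to the four non-essential variables $t_{21}$, $t_{23}$, $t_{31}$, $t_{32}$.

\subsection{A counterexample in dimension $5$}\label{subsection:dim5}

\noindent {\it Proof of Proposition \ref{Prop:dim5}.} Let $\omega$ be the standard complex symplectic form on $\C^4$. Let $\fg=\C^4\oplus\C\,\zeta$ be the Heisenberg algebra, with $\zeta$ central and $[v,\,w]=\omega(v,\,w)\,\zeta$. Let $X$ be the quotient of the corresponding simply connected complex Lie group by a lattice. It is a complex parallelisable nilmanifold, hence a Calabi-Yau page-$1$-$\partial\bar\partial$-manifold (see [PSU22, $\S.4$]).

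By [Sak76], the Fr\"olicher spectral sequence of $X$ is computed by the double complex $\Lambda^\bullet\fg^\star\otimes\Lambda^\bullet\bar\fg^\star$ of invariant forms. So $E_\infty^{4,\,1}(X)=H^4(\fg)\otimes H^1(\bar\fg)$. By Poincar\'e duality for $\fg$, both factors have dimension $4$. Thus,
$$\dim E_\infty^{4,\,1}(X)=16.$$

For an invariant metric, the Kuranishi forms $\psi(t)$ are invariant ([Rol11]), so they are linear maps $\bar\fg\to\fg$. Since $[\fg,\,\bar\fg]=0$, such a map $\psi$ is integrable if and only if $-\psi$ is a morphism of Lie algebras. As $\bar\fg\simeq\fg$, the map $t\mapsto-\psi(t)$ injects $\Kur(X)$ into the variety of Lie algebra endomorphisms of $\fg$.

An endomorphism is determined by its restriction to $\C^4$. This restriction consists of a linear form $\C^4\to\C\,\zeta$ and a linear map $T:\C^4\to\C^4$ with $T^\star\omega=\lambda\,\omega$ for some $\lambda\in\C$. The maps $T$ with $\lambda\neq 0$ form the conformal symplectic group, which has dimension $11$. If $\lambda=0$, the image of $T$ lies in a Lagrangian plane. These planes form a $3$-dimensional family, so such maps $T$ depend on at most $3+8=11$ parameters. Hence $\dim\Kur(X)\leq 4+11=15$. \hfill $\Box$

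\vspace{3ex}

\noindent {\bf References.}

\begingroup
\setlength{\parindent}{0pt}
\setlength{\parskip}{1ex}

[BG83]\, R. Bryant, P. Griffiths --- {\it Some Observations on the Infinitesimal Period Relations for Regular Threefolds with Trivial Canonical Bundle} --- Arithmetic and Geometry II, Progr. Math. {\bf 36}, Birkh\"auser (1983), 77--102.

[Bin80]\, J. Bingener --- {\it Offenheit der Versalit\"at in der analytischen Geometrie} --- Math. Z. {\bf 173} (1980), 241--281.

[BS76]\, C. B\u{a}nic\u{a}, O. St\u{a}n\u{a}\c{s}il\u{a} --- {\it Algebraic Methods in the Global Theory of Complex Spaces} --- Wiley (1976).

[Cle83]\, H. Clemens --- {\it Double Solids} --- Adv. Math. {\bf 47} (1983), 107--230.

[Cle02]\, H. Clemens --- {\it Cohomology and Obstructions II: Curves on $K$-trivial Threefolds} --- arXiv:math/0206219.

[FG65]\, W. Fischer, H. Grauert --- {\it Lokal-triviale Familien kompakter komplexer Mannigfaltigkeiten} --- Nachr. Akad. Wiss. G\"ottingen Math.-Phys. Kl. II (1965), 89--94.

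[FL22]\, R. Friedman, R. Laza --- {\it Deformations of Singular Fano and Calabi-Yau Varieties} --- arXiv:2203.04823.

[Fri86]\, R. Friedman --- {\it Simultaneous Resolution of Threefold Double Points} --- Math. Ann. {\bf 274} (1986), 671--689.

[Ghy95]\, \'E. Ghys --- {\it D\'eformations des structures complexes sur les espaces homog\`enes de $SL(2,\,\C)$} --- J. reine angew. Math. {\bf 468} (1995), 113--138.

[GM90]\, W. Goldman, J. Millson --- {\it The Homotopy Invariance of the Kuranishi Space} --- Illinois J. Math. {\bf 34} (1990), 337--367.

[Got04]\, R. Goto --- {\it Moduli Spaces of Topological Calibrations, Calabi-Yau, HyperK\"ahler, $G_2$ and Spin$(7)$ Structures} --- Internat. J. Math. {\bf 15} (2004), 211--257.

[Gra74]\, H. Grauert --- {\it Der Satz von Kuranishi f\"ur kompakte komplexe R\"aume} --- Invent. Math. {\bf 25} (1974), 107--142.

[Hit00]\, N. Hitchin --- {\it The Geometry of Three-Forms in Six Dimensions} --- J. Differential Geom. {\bf 55} (2000), 547--576.

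[JS19]\, D. Joyce, P. Safronov --- {\it A Lagrangian Neighbourhood Theorem for Shifted Symplectic Derived Schemes} --- Ann. Fac. Sci. Toulouse Math. {\bf 28} (2019), 831--908.

[Kaw92]\, Y. Kawamata --- {\it Unobstructed Deformations -- a Remark on a Paper of Z. Ran} --- J. Alg. Geom. {\bf 1} (1992), 183--190.

[Kur65]\, M. Kuranishi --- {\it New Proof for the Existence of Locally Complete Families of Complex Structures} --- Proc. Conf. Complex Analysis (Minneapolis, 1964), Springer (1965), 142--154.

[Man04]\, M. Manetti --- {\it Cohomological Constraint on Deformations of Compact K\"ahler Manifolds} --- Adv. Math. {\bf 186} (2004), 125--142.

[Man22]\, M. Manetti --- {\it Lie Methods in Deformation Theory} --- Springer Monographs in Mathematics (2022).

[Nak75]\, I. Nakamura --- {\it Complex Parallelisable Manifolds and Their Small Deformations} --- J. Differential Geom. {\bf 10} (1975), 85--112.

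[PSU22]\, D. Popovici, J. Stelzig, L. Ugarte --- {\it Deformations of Higher-Page Analogues of $\partial\bar\partial$-Manifolds} --- Math. Z. {\bf 300} (2022), 2611--2635.

[Ran92]\, Z. Ran --- {\it Deformations of Manifolds with Torsion or Negative Canonical Bundle} --- J. Alg. Geom. {\bf 1} (1992), 279--291.

[Rei87]\, M. Reid --- {\it The Moduli Space of $3$-folds with $K=0$ May Nevertheless Be Irreducible} --- Math. Ann. {\bf 278} (1987), 329--334.

[Rol11]\, S. Rollenske --- {\it The Kuranishi Space of Complex Parallelisable Nilmanifolds} --- J. Eur. Math. Soc. {\bf 13} (2011), 513--531.

[RT09]\, S. Rollenske, R. Thomas --- {\it Smoothing Nodal Calabi-Yau $n$-folds} --- J. Topol. {\bf 2} (2009), 405--421.

[Sak76]\, Y. Sakane --- {\it On Compact Complex Parallelisable Solvmanifolds} --- Osaka J. Math. {\bf 13} (1976), 187--212.

[Sch71]\, M. Schlessinger --- {\it Rigidity of Quotient Singularities} --- Invent. Math. {\bf 14} (1971), 17--26.

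[Tia87]\, G. Tian --- {\it Smoothness of the Universal Deformation Space of Compact Calabi-Yau Manifolds and Its Petersson-Weil Metric} --- Mathematical Aspects of String Theory, World Scientific (1987), 629--646.

[Tia92]\, G. Tian --- {\it Smoothing $3$-folds with Trivial Canonical Bundle and Ordinary Double Points} --- Essays on Mirror Manifolds, International Press (1992), 458--479.

[Tod89]\, A. N. Todorov --- {\it The Weil-Petersson Geometry of the Moduli Space of $SU(n\geq 3)$ (Calabi-Yau) Manifolds I} --- Comm. Math. Phys. {\bf 126} (1989), 325--346.

[WX25]\, X. Wan, W. Xia --- {\it Obstructions of Deforming Complex Structures and Cohomology Contractions} --- arXiv:2512.02446.

\endgroup

\end{document}
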